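\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb,url,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\sig}{\sigma}
\newcommand{\bs}{\backslash}
\newcommand{\lra}{\longrightarrow}
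\newcommand{\ssm}{\smallsetminus}
\newcommand{\conj}{\overline}
\newcommand{\wt}{\widetilde}

\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Convex cocompact subgroups of $\PU(n,1)$ whose lifts to the universal cover are not residually finite}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns residual finiteness of discrete subgroups of the connected covers of $\PU(n,1)$. For every $n \ge 3$ we construct a torsion-free, Zariski dense, convex cocompact subgroup of $\PU(n,1)$ whose preimage in a connected cover is residually finite only when that cover is a linear Lie group. These appear to be the first finitely generated discrete subgroups of connected simple Lie groups of real rank one that are not residually finite. As applications, we obtain a hyperbolic group that is linear over $\bbZ$ and has a central extension by $\bbZ/2$ that is not virtually torsion-free, and convex cocompact complex hyperbolic manifolds that are not virtually spin.
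\end{abstract}

\section{Introduction}\label{sec:Intro}

Our aim is to show that the failure of residual finiteness that Deligne found in nonlinear Lie groups of higher rank also occurs in real rank one. We first construct convex cocompact subgroups of $\PU(n,1)$, $n \ge 3$, whose preimages in the universal cover are not residually finite. We then give applications to hyperbolic groups and to complex hyperbolic manifolds.

\medskip

Finitely generated subgroups of a linear Lie group are residually finite by Malcev's theorem and virtually torsion-free by Selberg's lemma. Both statements can fail in a nonlinear cover. Deligne \cite{Deligne} proved that for $g \ge 2$, every finite index subgroup of the preimage of $\Sp_{2g}(\bbZ)$ in the universal cover of $\Sp_{2g}(\bbR)$ contains $2\pi_1(\Sp_{2g}(\bbR))$. Related examples are due to Millson \cite{Millson} and Raghunathan \cite{Raghunathan}. All of them rest on the congruence subgroup property for arithmetic groups of higher rank.

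In rank one, the only nonlinear connected simple Lie groups are covers of $\PU(n,1)$. For $1 \le d \le \infty$, let $G_d$ be the connected $d$-fold cover. Then $G_{n+1} = \SU(n,1)$, the universal cover is $G_\infty$, and $G_d$ is linear exactly when $d$ divides $n+1$. Stover and Toledo \cite[Qu.~1]{ST1} asked whether the preimage in $G_\infty$ of a lattice in $\PU(n,1)$ is always residually finite, and they proved this for some lattices in $\PU(2,1)$. It is now known for all cocompact arithmetic lattices of simple type, by Stover--Toledo \cite{ST2} and Hill \cite{Hill1}, and for all nonuniform arithmetic lattices in $\PU(2,1)$, by Hill \cite{Hill2}. Negative results for discrete subgroups in rank one have required infinite generation; see \cite{CremaschiSouto} and the survey \cite{StoverSurvey}. This leaves the following question, which contains that of Stover and Toledo and is a case of \cite[Qu.~1.1]{StoverSurvey}.

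\begin{qtn}\label{qtn:Main}
Let $\Lam < \PU(n,1)$ be a finitely generated discrete subgroup. Is the preimage of $\Lam$ in $G_d$ residually finite?
\end{qtn}

We show that the answer is no for every $n \ge 3$ and every nonlinear $G_d$. Let $\bbB^n$ be complex hyperbolic $n$-space. A discrete group of isometries of $\bbB^n$ is \emph{convex cocompact} if it acts cocompactly on a nonempty closed convex set, or equivalently if its orbits are quasiconvex. Such a group is Gromov hyperbolic, and in particular finitely presented.

\begin{thm}\label{thm:Main}
For every $n \ge 3$ there is a torsion-free, Zariski dense, convex cocompact subgroup $\Lam < \SU(n,1)$ with the following property. If
\[
1 \lra \pi_1(\SU(n,1)) \cong \bbZ \lra \wt{\Lam} \lra \Lam \lra 1
\]
is the preimage of $\Lam$ in the universal cover, then every finite index subgroup of $\wt{\Lam}$ contains $\pi_1(\SU(n,1))$. One can take $\Lam$ to be conjugate in $\GL_{n+1}(\bbC)$ to a subgroup of $\GL_{n+1}(\bbZ[e^{2\pi i/8}])$.
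\end{thm}

Since $\Lam$ is torsion-free, we can also regard it as a subgroup of $\PU(n,1)$.

\begin{cor}\label{cor:Covers}
Let $\Lam_d$ be the preimage of $\Lam < \PU(n,1)$ in $G_d$. Then $\Lam_d$ is residually finite if and only if $d$ divides $n+1$. For every other finite $d$, it is not virtually torsion-free.
\end{cor}

This gives a converse to Malcev's theorem for discrete subgroups in rank one, apart from two local isomorphism classes.

\begin{cor}\label{cor:RankOne}
Let $G$ be a connected Lie group whose Lie algebra is simple of real rank one and is not $\mathfrak{su}(1,1)$ or $\mathfrak{su}(2,1)$. Then all finitely generated discrete subgroups of $G$ are residually finite if and only if $G$ is linear.
\end{cor}

One motivation in \cite{ST1} was that a negative answer would produce a hyperbolic group that is not residually finite. Such groups were recently constructed by OpenAI \cite{OpenAI} from two-dimensional complexes; see also \cite{SandhuThom, LeeMiasnikov}. Those examples are torsion-free and so have trivial center. They therefore embed in no connected Lie group, since the adjoint representation would make them linear. Our construction is independent of them, and it shows that residual finiteness can already be lost by passing from a \emph{linear} hyperbolic group to a finite central extension.

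\begin{cor}\label{cor:Hyperbolic}
There is a torsion-free hyperbolic group $\Lam < \GL_{16}(\bbZ)$ that has, for every $k \ge 2$, a central extension by $\bbZ/k$ in which every finite index subgroup contains $\bbZ/k$. In particular, $\Lam$ is not good in the sense of Serre.
\end{cor}

Theorem~\ref{thm:Main} also has a geometric form. The tautological line bundle on $\bbB^n \subset \bbP^n$ descends to a line bundle $\calL$ on $M = \Lam \bs \bbB^n$, and $\calL^{n+1}$ is the canonical bundle. On a compact arithmetic ball quotient of simple type, $\calL$ acquires roots of all orders on finite covers \cite{ST2, Hill1}. For our manifolds it acquires none.

\begin{cor}\label{cor:Manifold}
For no $k \ge 2$ does $c_1(\calL)$ become divisible by $k$ on a finite cover of $M$. If $n$ is even, then no finite cover of $M$ is spin.
\end{cor}

We now describe the proof, which does not use the congruence subgroup property. The space of negative lines in $\bbC^{n-1,2}$ contains a $2$-sphere on which the tautological bundle has degree $-1$. We move this sphere into a finite union of hyperplanes of signature $(n-1,1)$. Each hyperplane gives a compact ball quotient, and these quotients form a diagram of projective varieties. Because of the sphere, any compatible system of finite covers of the tautological $\bbC^*$ bundles is trivial along the fibers. That is an algebraic statement, so it remains true after conjugating by an automorphism of $\bbC$. For a suitable automorphism, the conjugate diagram maps to a complex hyperbolic manifold $\Lam \bs \bbB^n$. Here $\Lam$ is a subgroup of an arithmetic lattice in $\SU(n,1) \times \SU(n,1)$ whose projection to one factor is convex cocompact.

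Several of these ingredients have a long history. Comparing the topology of conjugate varieties goes back to Serre \cite{Serre}. The fact that conjugating an arithmetic quotient permutes the archimedean places goes back to Doi and Naganuma \cite{DoiNaganuma}; see also Milne and Suh \cite{MilneSuh}. We track it with Shimura's families of abelian varieties \cite{Shimura} and the special homomorphisms of Kudla and Rapoport \cite{KudlaRapoport}, except that our Riemann forms are allowed to be indefinite. Reducible varieties were used to prescribe topology by Simpson \cite{Simpson} and Kapovich--Koll\'ar \cite{KapovichKollar}. Our proof of convex cocompactness is a combination argument of the kind found in \cite{Gitik, BakerCooper}.

\begin{rem}
Our method does not produce lattices; see Remark~\ref{rem:NotLattice}. We therefore do not settle the question of Stover and Toledo in its original form. We also leave Question~\ref{qtn:Main} open for $n = 2$.
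\end{rem}

The sections are arranged as follows. In \S\ref{sec:RF} we restate Theorem~\ref{thm:Main} in terms of covering spaces and recall how these behave under conjugation. The hyperplanes are chosen in \S\ref{sec:Arrangement}, and the convex cocompact groups are constructed in \S\ref{sec:CC}. In \S\ref{sec:Families} we relate the two using abelian varieties. The results stated above are proved in \S\ref{sec:Proofs}.

\section{Residual finiteness and covering spaces}\label{sec:RF}

For a complex vector space $V$ with a hermitian form $h$, let $V^-$ be the set of \emph{negative vectors}, those with $h(v,v) < 0$. Hermitian forms are linear in the first variable. If $V$ has signature $(k,1)$, the negative lines in $V$ form a ball $\bbB(V) \cong \bbB^k$.

We call a covering of the total space of a $\bbC^*$ bundle \emph{fiberwise trivial} if its restriction to each fiber $\bbC^*$ is a trivial covering.

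\begin{lem}\label{lem:Cone}
Let $V$ have signature $(n,1)$, and let $\Lam < \SU(V)$ be discrete and torsion-free, so that $\Lam \bs V^-$ is a $\bbC^*$ bundle over $\Lam \bs \bbB(V)$. Then every finite index subgroup of $\wt{\Lam}$ contains $\pi_1(\SU(V))$ if and only if every finite covering of $\Lam \bs V^-$ is fiberwise trivial.
\end{lem}

\begin{proof}
As in \cite[\S 3.4]{ST1}, the vectors of norm $-1$ form the homogeneous space $\SU(V)/\SU(n)$. This is an equivariant deformation retract of $V^-$. Since $\SU(n)$ is connected and simply connected, we have $\pi_1(V^-) \cong \pi_1(\SU(V))$ and
\[
\pi_1(\Lam \bs V^-) \cong \pi_1(\Lam \bs \SU(V)) \cong \wt{\Lam}.
\]
As $\bbB(V)$ is contractible, the central subgroup $\pi_1(V^-)$ is generated by the loop around any fiber. The lemma follows.
\end{proof}

Let $\tau$ be a field automorphism of $\bbC$. Base change along $\tau$ takes a complex variety $X$ to its \emph{conjugate} $X^\tau$, and likewise for morphisms, vector bundles, and abelian schemes. It preserves connectedness and ampleness, and it commutes with fiber products.

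By the Riemann existence theorem \cite[Exp.~XII, Thm.~5.1]{SGA1}, taking complex points is an equivalence from finite \'etale covers of $X$ to finite coverings of $X(\bbC)$. Applying this to $X$ and $X^\tau$ gives the following.

\begin{lem}\label{lem:Riemann}
Conjugation induces an equivalence between the categories of finite coverings of $X(\bbC)$ and of $X^\tau(\bbC)$. It preserves trivial coverings and commutes with pullback along morphisms of varieties. \qed
\end{lem}

\section{An arrangement of hyperplanes}\label{sec:Arrangement}

\subsection{Hermitian lattices}\label{ssec:Lattices}

Set $\zeta = e^{2\pi i/8}$, $E = \bbQ(\zeta) = \bbQ(i, \sqrt{2})$, and $\calO = \bbZ[\zeta]$. The ring $\calO$ is a principal ideal domain, and its different is $4\calO$. Let $\sig_1 : E \to \bbC$ be the inclusion, and let $\sig_2$ be the embedding with
\[
\sig_2(i) = i, \qquad \sig_2(\sqrt{2}) = -\sqrt{2}.
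\]
The other two embeddings of $E$ are their complex conjugates.

A \emph{hermitian lattice} is a free $\calO$-module $L$ of finite rank with a nondegenerate hermitian form $h : L \times L \to \calO$. For $e = 1,2$, let $L^{(e)}$ be the hermitian space $L \otimes_{\calO, \sig_e} \bbC$. Then
\[
L \otimes_\bbZ \bbR = L^{(1)} \oplus L^{(2)}.
\]
We call the signature of $L^{(e)}$ the signature of $L$ at $\sig_e$.

For an integer $N \ge 3$, let $\Gam(L,N)$ be the group of isometries of $L$ that act trivially on $L/NL$. It is discrete in $\U(L^{(1)}) \times \U(L^{(2)})$, and it is torsion-free by Minkowski's lemma. The determinant of any element is an algebraic integer all of whose conjugates have absolute value one. Hence it is a root of unity, and it equals $1$ because it is congruent to $1$ modulo $N$.

We use two standard results of reduction theory \cite{BHC}. First, $\Gam(L,N)$ has finitely many orbits on the vectors of $L$ with a given nonzero norm. Second, if a hermitian space over $E$ has signature $(k,1)$ at one of the $\sig_e$ and is definite at the other, then arithmetic subgroups of its unitary group act properly discontinuously and cocompactly on $\bbB^k$.

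\subsection{Choosing the hyperplanes}\label{ssec:Sphere}

For the rest of the paper, fix $n \ge 3$ and let $L$ be $\calO^{n+1}$ with the diagonal form
\[
h = \mathrm{diag}\left(1, \dots, 1,\ 1-\sqrt{2},\ 1-\sqrt{2}\right).
\]
It has signature $(n-1,2)$ at $\sig_1$ and is positive definite at $\sig_2$. If $y \in L^{(1)}$ is negative, then $y^\perp$ has signature $(n-1,1)$.

\begin{prop}\label{prop:Sphere}
There are pairwise nonproportional vectors $y_1, \dots, y_m \in L$, negative at $\sig_1$, such that the cones $C_j = (y_j^\perp)^- \subset L^{(1)}$ have the following properties.
\begin{enumerate}
\item The union $C = C_1 \cup \dots \cup C_m$ is path connected.
\item For every $v \in C$, the loop $t \mapsto e^{2\pi i t} v$ is null-homotopic in $C$.
\end{enumerate}
\end{prop}

These loops are essential in each single $C_j$, so necessarily $m \ge 2$.

\begin{proof}
Identify $L^{(1)}$ with $\bbC^{n-1} \oplus \bbC^2$ so that $(u,w)$ has norm $|u|^2 - |w|^2$, and write $\langle\, ,\rangle$ for the standard positive definite forms on the two summands. Let $\calN$ be the space of negative lines in $L^{(1)}$, and define
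\[
\pi : \calN \lra \bbP^1, \qquad [u,w] \longmapsto [w].
\]
The $\bbC^*$ bundle $(L^{(1)})^- \to \calN$ is the pullback under $\pi$ of the Hopf bundle $\bbC^2 \ssm \{0\} \to \bbP^1$. Give $\bbP^1$ the chordal metric $\rho$, normalized so that
\[
\rho\big([w], b^\perp\big) = \frac{|\langle w, b \rangle|}{|w|\,|b|}.
\]
Antipodal points are then at distance $1$.

Take the barycentric subdivision of a fine triangulation of $\bbP^1$, so that all triangles have diameter less than $1/5$. Its vertices are colored $0, 1, 2$, and each triangle has one vertex of each color. Let $e_0 = 0$, and let $e_1, e_2$ be orthonormal vectors in $\bbC^{n-1}$. This is where we use $n \ge 3$. For a vertex $q$ of color $k$, choose a unit vector $w_q$ representing $q$ and set
\[
x_q = (e_k/2,\, w_q).
\]
This vector is negative, and the three vectors belonging to any triangle are linearly independent.

Let $\Delta$ be a triangle with vertices $q_0, q_1, q_2$, indexed by color. Choose a unit vector $b \perp w_{q_0}$ and set
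\[
a = 2\, \conj{\langle w_{q_1}, b \rangle}\, e_1 + 2\, \conj{\langle w_{q_2}, b \rangle}\, e_2, \qquad y_\Delta = (a,b).
\]
Then $y_\Delta$ is $h$-orthogonal to $x_{q_0}, x_{q_1}, x_{q_2}$. Since $|\langle w_{q_k}, b\rangle| < 1/5$, we have
\begin{equation}\label{eq:Open}
|a| < \tfrac{3}{5}|b|, \qquad \rho(q, b^\perp) < \tfrac{1}{5} \quad \text{for all } q \in \Delta.
\end{equation}
In particular $y_\Delta$ is negative.

The rational vectors $L \otimes \bbQ$ are dense in $L^{(1)}$, so we can replace each $x_q$ by a nearby rational vector. The orthogonal complement of $x_{q_0}, x_{q_1}, x_{q_2}$ then moves only slightly and becomes a rational subspace. It therefore contains a rational vector $y_\Delta = (a,b)$ that still satisfies \eqref{eq:Open}, and after scaling we have $y_\Delta \in L$. Let $y_1, \dots, y_m$ be the vectors $y_\Delta$, keeping only one on each line. Each $C_j$ is path connected, and the cones of two triangles with a common vertex $q$ both contain $x_q$. This proves part 1.

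For a simplex $S$ of the triangulation, the span of the $x_q$ with $q \in S$ contains a negative vector and lies in a space $y_\Delta^\perp$ of signature $(n-1,1)$. Its negative lines therefore form a ball $B_S \subset \calN$. Balls are contractible, so by extending over successive skeleta we obtain a continuous map $s : \bbP^1 \to \calN$ with $s(S) \subset B_S$ for every $S$.

Let $q \in \Delta$ and write $s(q) = [u,w]$. Since $(u,w)$ is negative and orthogonal to $y_\Delta$,
\[
|\langle w, b \rangle| = |\langle u, a \rangle| < \tfrac{3}{5}|w|\,|b|.
\]
Together with \eqref{eq:Open}, this gives $\rho(\pi(s(q)), q) < 4/5$. Thus $\pi \circ s$ sends no point to its antipode, and it is homotopic to the identity. The pullback under $s$ of the bundle $(L^{(1)})^- \to \calN$ is therefore isomorphic to the Hopf bundle, whose total space is simply connected. This total space maps to $C$, taking fibers isomorphically to punctured lines. That proves part 2 for one $v \in C$, and hence for all $v$ by part 1.
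\end{proof}

Fix vectors as in Proposition~\ref{prop:Sphere}, and let
\[
T_{jk} = h(y_j, y_k) \in \calO
\]
be the entries of their Gram matrix $T$. Then $\sig_1(T_{jj}) < 0 < \sig_2(T_{jj})$, and every $2 \times 2$ principal submatrix of $\sig_2(T)$ is positive definite. The level $N$ will be chosen after $T$.

\section{Constructing convex cocompact groups}\label{sec:CC}

A \emph{marked lattice} of level $N \ge 3$ is a hermitian lattice $L'$ of signature $(n,1)$ at both $\sig_1$ and $\sig_2$, together with an $\calO$-linear isomorphism
\[
\eta : L/NL \lra L'/NL'
\]
that preserves the hermitian forms modulo $N$. Its automorphism group is $\Gam(L',N)$. Marked lattices of every level will be produced in \S\ref{sec:Families}.

We attach a graph $\calG(L')$ to a marked lattice. A \emph{vertex of type $j$} is a pair $(j,y)$, with $1 \le j \le m$ and $y \in L'$, such that
\[
h(y,y) = T_{jj}, \qquad y \equiv \eta(y_j) \pmod{NL'}.
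\]
Any two vertices $(j,y)$ and $(k,y')$ satisfy
\begin{equation}\label{eq:Congruence}
h(y,y') \equiv T_{jk} \pmod{N\calO}.
\end{equation}
We call them \emph{adjacent} if $h(y,y') = T_{jk}$. Thus every vertex is adjacent to itself. The group $\Gam(L',N)$ acts on $\calG(L')$ with finitely many orbits of vertices. In this section we prove the following.

\begin{prop}\label{prop:CC}
There is an $N_0$, depending only on $n$ and $T$, with the following property. Let $L'$ be a marked lattice of level $N \ge N_0$, let $\calC$ be a connected component of $\calG(L')$, and let $\Lam$ be the stabilizer of $\calC$ in $\Gam(L',N)$. Then $\sig_2$ embeds $\Lam$ as a discrete, torsion-free, convex cocompact subgroup of $\SU(n,1)$. If $\calC$ has more than one vertex, then this subgroup is Zariski dense.
\end{prop}

\subsection{Local geometry}\label{ssec:Local}

Write $V_e = (L')^{(e)}$. A vertex $v = (j,y)$ determines a point $[y] \in \bbB(V_1)$ and a totally geodesic hyperplane $B_v = \bbB(y^\perp) \subset \bbB(V_2)$. Note that $y^\perp$ is positive definite at $\sig_1$.

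We normalize the metrics on both balls so that $\cosh d([x],[x']) = |h(x,x')|$ for vectors $x, x'$ of norm $-1$. If $W$ is a positive definite subspace and $x_W$ is the orthogonal projection of such a vector $x$ to $W$, then
\begin{equation}\label{eq:Distance}
\sinh^2 d\big([x], \bbB(W^\perp)\big) = h(x_W, x_W).
\end{equation}

\begin{lem}\label{lem:Angle}
Adjacent vertices of the same type are equal. Moreover, there is a constant $c$, depending only on $n$ and $T$, with the following property. If $v$ and $v'$ are adjacent, $p \in B_v$, and $p' \in B_{v'}$, then there is a point $o \in B_v \cap B_{v'}$ with
\[
d(p,o) + d(o,p') \le d(p,p') + c.
\]
\end{lem}

\begin{proof}
Let $v = (j,y)$ and $v' = (k,y')$ be adjacent. If $j = k$, then $y - y'$ is orthogonal to $y$ and has norm zero. Since $y^\perp$ is definite at $\sig_1$, we get $y = y'$, and we can take $o = p$.

Suppose that $j \ne k$. The span $W$ of $y$ and $y'$ in $V_2$ is a positive definite plane, so $B_v \cap B_{v'} = \bbB(W^\perp)$ is nonempty. Choose $\delta$ so that geodesic triangles in $\bbB^n$ are $\delta$-slim. Using a triangle with vertices $p$, $p'$, and a point of $B_v \cap B_{v'}$, we see that the geodesic $[p,p']$ lies within $\delta$ of $B_v \cup B_{v'}$. By connectedness it contains a point $[x]$ within $\delta$ of both hyperplanes.

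Take $h(x,x) = -1$. Then \eqref{eq:Distance} bounds $|h(x,y)|$ and $|h(x,y')|$ in terms of $\delta$ and $T$. The Gram matrix of the basis $y,y'$ of $W$ is a submatrix of $\sig_2(T)$, so $h(x_W,x_W)$ is also bounded in terms of $\delta$ and $T$. By \eqref{eq:Distance} again, $[x]$ is within a bounded distance $c/2$ of a point $o \in B_v \cap B_{v'}$. The triangle inequality finishes the proof.
\end{proof}

Set $\mu = \max |\sig_e(T_{jk})|$, where the maximum is over all $e,j,k$, and define $D \ge 0$ by
\[
\cosh^2 D = \max_{j,k} \frac{|\sig_1(T_{jk})|^2}{\sig_1(T_{jj} T_{kk})}.
\]
Adjacent vertices determine points of $\bbB(V_1)$ at distance at most $D$.

\begin{lem}\label{lem:Transitive}
Let $R > 0$, and suppose that
\begin{equation}\label{eq:Level}
N > \mu\,(1 + \cosh 2D + \cosh 2R).
\end{equation}
If two vertices $v$ and $v'$ are adjacent to a common vertex, and some point of $\bbB(V_2)$ is within $R$ of both $B_v$ and $B_{v'}$, then $v$ and $v'$ are adjacent.
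\end{lem}

\begin{proof}
Let $v = (j,y)$ and $v' = (k,y')$. The points $[y], [y'] \in \bbB(V_1)$ are at distance at most $2D$, so
\[
|\sig_1(h(y,y'))| \le \mu \cosh 2D.
\]
Now work in $V_2$, and let $[x]$ be within $R$ of both hyperplanes, with $h(x,x) = -1$. By \eqref{eq:Distance} we have $|h(y,x)|^2 \le \mu \sinh^2 R$. The projection of $y$ to the positive definite space $x^\perp$ therefore has norm at most $\mu \cosh^2 R$. The same holds for $y'$, so
\[
|\sig_2(h(y,y'))| \le \mu (\sinh^2 R + \cosh^2 R) = \mu \cosh 2R.
\]
By \eqref{eq:Congruence} and \eqref{eq:Level}, $(h(y,y') - T_{jk})/N$ is an algebraic integer all of whose conjugates have absolute value less than one. Hence it is zero.
\end{proof}

\subsection{From local to global}\label{ssec:Global}

We use Gromov's local-to-global principle and the stability of quasigeodesics \cite[Ch.~3]{CDP} in the following form. Given the constant $c$ of Lemma~\ref{lem:Angle}, there are $R > 0$ and $\kappa \ge 1$ such that the following holds in $\bbB^n$.
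\begin{itemize}
\item[$(*)$] Consider a rectifiable path from $p$ to $p'$. Suppose that the length of each subpath of length at most $R$ exceeds the distance between its endpoints by at most $c+1$. Then the path has length at most $\kappa\, d(p,p') + \kappa$, and it is at Hausdorff distance at most $\kappa$ from $[p,p']$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:CC}]
Fix $R$ and $\kappa$ as in $(*)$, and let $N_0 \ge 3$ satisfy \eqref{eq:Level}. These constants depend only on $n$ and $T$. By \S\ref{ssec:Lattices}, $\sig_2$ embeds $\Lam$ as a torsion-free subgroup of $\SU(V_2) \cong \SU(n,1)$.

Let $v, v' \in \calC$, $p \in B_v$, and $p' \in B_{v'}$. A \emph{chain} from $(v,p)$ to $(v',p')$ consists of vertices $v = v_0, \dots, v_k = v'$, each adjacent to the next, and points $p = p_0, \dots, p_{k+1} = p'$ with $p_l, p_{l+1} \in B_{v_l}$. It determines a broken geodesic through the points $p_l$, whose length we call the length of the chain. Chains exist because $\calC$ is connected and the hyperplanes of adjacent vertices meet. Since vertices may be repeated, we can subdivide a chain at any point of its broken geodesic.

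In a chain of length at most $R$, every $B_{v_l}$ comes within $R$ of $p_0$. By Lemma~\ref{lem:Transitive} and induction on $l$, every $v_l$ is adjacent to $v_0$. Thus:
\begin{equation}\label{eq:Short}
\text{The end vertices of a chain of length at most $R$ are adjacent.}
\end{equation}

Now choose a chain from $(v,p)$ to $(v',p')$ whose length is within $1$ of the infimum. By \eqref{eq:Short} and Lemma~\ref{lem:Angle}, a subchain of length at most $R$ can be replaced by a chain with the same ends whose length exceeds the distance between its endpoints by at most $c$. This replacement shortens the whole chain by at most $1$. Hence our chain satisfies the hypothesis of $(*)$. We draw two conclusions.

First, $\Lam$ is discrete in $\SU(V_2)$. Fix $v = (j,y) \in \calC$ and $p \in B_v$, and suppose that $\gam \in \Lam$ satisfies $d(p, \gam p) \le r$. By $(*)$ there is a chain from $(v,p)$ to $(\gam v, \gam p)$ of length at most $\kappa r + \kappa$. Cut it into $k = \lceil (\kappa r + \kappa)/R \rceil$ chains of length at most $R$. By \eqref{eq:Short}, $v$ and $\gam v$ are joined by at most $k$ edges of $\calC$, so $\gam$ moves $[y] \in \bbB(V_1)$ by at most $kD$. Thus $\gam$ lies in a compact subset of $\U(V_1) \times \U(V_2)$ determined by $r$. Only finitely many elements of $\Gam(L',N)$ lie in this set.

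Second, every geodesic joining two points of
\[
\Omega = \bigcup_{v \in \calC} B_v
\]
lies within $\kappa$ of $\Omega$, since the broken geodesic of a chain lies in $\Omega$. An element of $\Gam(L',N)$ that takes one vertex of $\calC$ into $\calC$ belongs to $\Lam$. Therefore $\Lam$ has finitely many orbits on the vertices of $\calC$, and it contains the full stabilizer in $\Gam(L',N)$ of each vertex $v = (j,y)$ of $\calC$. This stabilizer is an arithmetic subgroup of the unitary group of $y^\perp$, so it acts cocompactly on $B_v$. It follows that $\Omega$ is at finite Hausdorff distance from any $\Lam$-orbit. The orbits are thus quasiconvex, and $\Lam$ is convex cocompact.

Finally, suppose that $\calC$ contains distinct adjacent vertices $(j,y)$ and $(k,y')$. Then $j \ne k$, so $y$ and $y'$ are linearly independent. By the Borel density theorem applied to their stabilizers, the Lie algebra $\mathfrak{h}$ of the Zariski closure of $\Lam$ contains $\mathfrak{su}(y^\perp)$ and $\mathfrak{su}(y'^\perp)$. Write $\mathfrak{su}(V_2) = \mathfrak{u} \oplus \mathfrak{p}$, where $\mathfrak{u}$ is the stabilizer of the line $\bbC y$ and $\mathfrak{p} \cong y^\perp$. As a real $\mathfrak{su}(y^\perp)$-module, $\mathfrak{p}$ is irreducible and does not occur in $\mathfrak{u}$. Since $\mathfrak{su}(y'^\perp)$ does not preserve $\bbC y$, we get $\mathfrak{p} \subset \mathfrak{h}$. But $\mathfrak{p}$ generates $\mathfrak{su}(V_2)$, so $\Lam$ is Zariski dense.
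\end{proof}

\begin{rem}\label{rem:NotLattice}
For large $N$ the group $\Lam$ is not a lattice. If it were, it would be cocompact, and quasiconvexity would make $\Omega$ $(\kappa+1)$-dense in $\bbB^n$. On the other hand, fix a radius $r$. Any two of the hyperplanes $B_v$, $v \in \calC$, that meet a given ball of radius $r$ are joined by a chain of length at most $2\kappa r + \kappa$. Once $N$ is large in terms of $r$, their vertices are adjacent by the argument for \eqref{eq:Short}, so there are at most $m$ such hyperplanes. For large $r$, a comparison of volumes contradicts the density of $\Omega$.
\end{rem}

\section{Families of abelian varieties and their conjugates}\label{sec:Families}

We now return to the lattice $L$ of \S\ref{ssec:Sphere} and fix $N \ge 3$. In this section we realize quotients of the cones $C_j$ as algebraic varieties, and we show that their conjugates are described by marked lattices.

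We use the following standard facts about a complex abelian variety $A$; see \cite{BirkenhakeLange}. The space $H_1(A,\bbR)$ is identified with $\Lie(A)$, and so has a complex structure $J$. A homomorphism $\lam : A \to A^\vee$ is equivalent to an integral bilinear form $\psi$ on $H_1(A,\bbZ)$ that is invariant under $J$. It comes from a line bundle exactly when $\psi$ is alternating. We fix the sign so that it is then a polarization exactly when $\psi(x,Jx) > 0$ for all $x \ne 0$. The Weil pairing $e_\lam$ on $A[N] = H_1(A,\bbZ/N)$ is $\exp(\pm 2\pi i \psi/N)$, with a universal sign.

\subsection{The families}\label{ssec:Families}

To a hermitian form $h$ with values in $\calO$ we associate
\begin{equation}\label{eq:Psi}
\psi(x,x') = \tfrac{1}{4} \tr_{E/\bbQ}\big(i\, h(x,x')\big).
\end{equation}
Since the different of $\calO$ is $4\calO$, this is a bijection from $\calO$-valued hermitian forms to integral alternating forms satisfying $\psi(ax,x') = \psi(x,\conj{a}x')$ for all $a \in \calO$. For a vector $x$ in either of the two associated complex hermitian spaces,
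\begin{equation}\label{eq:Sign}
\psi(x, ix) = \tfrac{1}{2} h(x,x).
\end{equation}

Let $A_0$ be the abelian surface $(\calO \otimes \bbR)/\calO$, with $J$ equal to multiplication by $i \in \calO$. The form $h(a,b) = a\conj{b}$ gives an alternating form $\psi_0$ and a principal polarization $\lam_0$ of $A_0$.

For a negative line $\ell \subset L^{(1)}$, let $J_\ell$ be the complex structure on $L \otimes \bbR$ that equals $-i$ on $\ell$ and $i$ on $\ell^\perp \oplus L^{(2)}$. Let $A_\ell$ be the complex torus $(L \otimes \bbR, J_\ell)/L$. The operator $J_\ell$ commutes with $\calO$ and preserves $\psi$. Note that the line $\ell \subset L \otimes \bbR$ is the $(-i)$-eigenspace of $i \in \calO$ acting on the complex vector space $\Lie(A_\ell)$.

The tori $A_\ell$ vary holomorphically with $\ell$, as in \cite{Shimura}. Indeed, the $\sig_1$-eigenspace of $\calO$ in $L \otimes_\bbZ \bbC$ is $L^{(1)}$, and $\psi$ identifies the $\conj{\sig}_1$-eigenspace with its dual. The kernel of $L \otimes_\bbZ \bbC \to \Lie(A_\ell)$ is the sum of $\ell$, its annihilator in that dual, and the $\conj{\sig}_2$-eigenspace.

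Let $\calI$ be the collection of nonempty subsets $I \subset \{1, \dots, m\}$ for which
\[
C_I = \bigcap_{j \in I} C_j
\]
is nonempty. For $I \in \calI$, let $W_I \subset L \otimes \bbQ$ be the orthogonal complement of $\{y_j : j \in I\}$. Then $W_I$ has signature $(k,1)$ at $\sig_1$ for some $k \ge 0$, and it is positive definite at $\sig_2$. Let $\bbB_I = C_I/\bbC^*$ be its ball, and let $\Gam_I$ be the subgroup of $\Gam(L,N)$ fixing every $y_j$ with $j \in I$. This is a torsion-free arithmetic subgroup of $\U(W_I)$. Hence
\[
X_I = \Gam_I \bs \bbB_I
\]
is a connected smooth projective variety, possibly a point.

The tori $A_\ell$, $\ell \in \bbB_I$, descend to a holomorphic family $\calA_I \to X_I$. The form $\psi$ is not a polarization of this family, because $\ell^\perp$ is indefinite. However, we obtain a $\Gam_I$-invariant polarization by keeping $h$ on $W_I$, replacing it on $W_I^\perp$ with a totally positive definite form, and clearing denominators. Since $X_I$ is projective, GAGA shows that $\calA_I$ is an abelian scheme and that the following holomorphic data are algebraic.
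\begin{enumerate}
\item[(a)] The action of $\calO$ on $\calA_I$.

\item[(b)] The isogeny $\lam : \calA_I \to \calA_I^\vee$ defined by $\psi$. On each fiber it comes from a line bundle, and $\lam \circ a = \conj{a}^\vee \circ \lam$ for $a \in \calO$.

\item[(c)] For $j \in I$, the $\calO$-linear homomorphism $u_j : A_0 \times X_I \to \calA_I$ induced by $a \mapsto a y_j$. It is holomorphic because $y_j \perp \ell$. For $j,k \in I$ we have
\begin{equation}\label{eq:Gram}
u_k^\vee \circ \lam \circ u_j = \lam_0 \circ T_{jk}.
\end{equation}

\item[(d)] For $x \in L/NL$, the homomorphism $\eta(x) : A_0[N] \times X_I \to \calA_I[N]$ induced by $a \mapsto ax$. On each fiber $A$, this gives an $\calO$-linear isomorphism $\eta : L/NL \to \Hom_\calO(A_0[N], A[N])$. It satisfies $\eta(y_j) = u_j|_{A_0[N]}$ for $j \in I$, and
\begin{equation}\label{eq:Weil}
e_\lam\big(\eta(x)a,\ \eta(x')b\big) = e_{\lam_0}\big(h(x,x')a,\ b\big), \qquad a, b \in A_0[N].
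\end{equation}
\end{enumerate}
We also record the positivity that $\lam$ does have.
\begin{enumerate}
\item[(e)] For $j \in I$ and each fiber $A$, the restriction of $\lam$ to the identity component of $\ker(u_j^\vee \circ \lam) \subset A$ is a polarization.
\end{enumerate}
Indeed, the first homology group of this abelian subvariety is $L \cap y_j^\perp$. The orthogonal complement of $\ell$ in $y_j^\perp$ is positive definite at $\sig_1$, and $L^{(2)}$ is positive definite, so (e) follows from \eqref{eq:Sign}.

The $(-i)$-eigenspaces of $i \in \calO$ form an algebraic line subbundle of $\Lie(\calA_I)$. Let $Y_I \to X_I$ be the complement of its zero section. Since the eigenspace in $\Lie(A_\ell)$ is $\ell$, we have a homeomorphism
\begin{equation}\label{eq:Y}
Y_I(\bbC) \cong \Gam_I \bs C_I,
\end{equation}
under which the fibers correspond to the punctured lines in $C_I$.

For $I \subset I'$ in $\calI$, the inclusion $C_{I'} \subset C_I$ induces a morphism $X_{I'} \to X_I$. The pullback of $\calA_I$ is $\calA_{I'}$, compatibly with the data (a)--(d). We obtain morphisms
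\[
r_{II'} : Y_{I'} \lra Y_I
\]
with $r_{II'} \circ r_{I'I''} = r_{II''}$. Under \eqref{eq:Y} they are induced by the inclusions of cones.

\subsection{The conjugate families}\label{ssec:Conjugates}

Choose an automorphism $\tau$ of $\bbC$ with $\tau(i) = i$ and $\tau(\sqrt{2}) = -\sqrt{2}$.

\begin{lem}\label{lem:A0}
There is an $\calO$-linear isomorphism $(A_0^\tau, \lam_0^\tau) \cong (A_0, \lam_0)$.
\end{lem}

\begin{proof}
The $\calO$-module $H_1(A_0^\tau, \bbZ)$ is free of rank one. Since $\tau(i) = i$, its complex structure is still multiplication by $i \in \calO$. In terms of a generator, $\lam_0^\tau$ corresponds under \eqref{eq:Psi} to a hermitian form $\varepsilon a \conj{b}$ with $\varepsilon \in \bbZ[\sqrt{2}]$. As $\lam_0^\tau$ is a principal polarization, $\varepsilon$ is a totally positive unit. The fundamental unit $1 + \sqrt{2}$ has norm $-1$, so $\varepsilon$ is the square of a unit of $\bbZ[\sqrt{2}]$. After changing the generator we have $\varepsilon = 1$.
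\end{proof}

Fix one such isomorphism and use it for all $I$. Statements (a)--(e) concern homomorphisms, Weil pairings, and ampleness, so they also hold for the conjugate data on $\calA_I^\tau \to X_I^\tau$.

For $p \in X_I^\tau(\bbC)$, let $A_p$ be the fiber of $\calA_I^\tau$ over $p$ and set $L_p = H_1(A_p, \bbZ)$. By (a), (b), and \eqref{eq:Psi}, this is a hermitian lattice of rank $n+1$. For $j \in I$, let $y_j(p) \in L_p$ be the image of $1 \in \calO = H_1(A_0,\bbZ)$ under $u_j^\tau$. By (d) we have an isomorphism
\[
\eta_p : L/NL \lra \Hom_\calO(A_0[N], A_p[N]) = L_p/NL_p.
\]
The lattices $L_p$ form a local system on $X_I^\tau(\bbC)$, in which the hermitian form, the vectors $y_j(p)$, and $\eta_p$ are locally constant. The next result shows that conjugation has moved one negative direction from $\sig_1$ to $\sig_2$.

\begin{prop}\label{prop:Conjugate}
For $I \in \calI$ and $p \in X_I^\tau(\bbC)$, the following hold.
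\begin{enumerate}
\item The pair $(L_p, \eta_p)$ is a marked lattice of level $N$.
\item The pairs $(j, y_j(p))$, $j \in I$, are pairwise adjacent vertices of $\calG(L_p)$.
\item The fiber of $Y_I^\tau$ over $p$, as a subset of $\Lie(A_p) = L_p \otimes \bbR$, is the set of nonzero vectors in a negative line $\ell_p \subset L_p^{(2)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $h_p$ and $\psi_p$ be the forms on $L_p$. The conjugates of \eqref{eq:Gram} and \eqref{eq:Weil} say that, for all $a,b \in \calO$,
\begin{align*}
\psi_p\big(a\, y_j(p),\ b\, y_k(p)\big) &= \psi_0(T_{jk}\, a,\ b), \\
\psi_p\big(a\, \eta_p(x),\ b\, \eta_p(x')\big) &\equiv \psi_0\big(h(x,x')\,a,\ b\big) \pmod N.
\end{align*}
Since $\psi_0$ is unimodular, it follows that $h_p(y_j(p), y_k(p)) = T_{jk}$ and that $\eta_p$ preserves the hermitian forms modulo $N$. Also $y_j(p) \equiv \eta_p(y_j)$ by (d). It remains to prove part 3 and to show that $L_p$ has signature $(n,1)$ at both embeddings.

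The variety $A_p$ is the conjugate of some $A_\ell$, so $\Lie(A_p) = \Lie(A_\ell) \otimes_{\bbC,\tau} \bbC$. Since $\tau(i) = i$, the $(-i)$-eigenspace $\ell_p$ of $i \in \calO$ on $\Lie(A_p)$ is the conjugate of the corresponding eigenspace in $\Lie(A_\ell)$. It is therefore a line, and its nonzero vectors form the fiber of $Y_I^\tau$. The element $\sqrt{2} \in \calO$ acts on $\ell_p$ by $\tau(\sqrt{2}) = \sig_2(\sqrt{2})$. Hence $\ell_p \subset L_p^{(2)}$.

Let $J$ be the complex structure of $A_p$. On $L_p \otimes \bbR$, the operator $-Ji$ is an $\calO$-linear involution preserving $\psi_p$, and therefore preserving $h_p$. Its $(-1)$-eigenspace is $\ell_p$. Thus $J$ equals $-i$ on $\ell_p$ and $i$ on the orthogonal complement of $\ell_p$. Fix $j \in I$. Since $u_j^\tau$ is holomorphic and $\calO$-linear, we have $J y_j(p) = i\, y_j(p)$, so $\ell_p \subset y_j(p)^\perp$.

By the conjugate of (e), $\psi_p(x, Jx) > 0$ for all nonzero $x \in y_j(p)^\perp \subset L_p \otimes \bbR$. By \eqref{eq:Sign}, the form $h_p$ is negative on $\ell_p$ and positive definite on the orthogonal complement of $\ell_p$ in $y_j(p)^\perp$. Hence $y_j(p)^\perp$ has signature $(n,0)$ at $\sig_1$ and $(n-1,1)$ at $\sig_2$. The vector $y_j(p)$ has norm $T_{jj}$, which is negative at $\sig_1$ and positive at $\sig_2$. Therefore $L_p$ has signature $(n,1)$ at both embeddings.
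\end{proof}

\section{Proofs of the main results}\label{sec:Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Take $N \ge N_0$, with $N_0$ as in Proposition~\ref{prop:CC}. We first define $\Lam$ and map the conjugate diagram to its $\bbC^*$ bundle.

By Proposition~\ref{prop:Conjugate}, each $p \in X_I^\tau(\bbC)$ determines a marked lattice $L_p$ and a component $\calC_p$ of $\calG(L_p)$, namely the one containing the vertices $(j,y_j(p))$ for $j \in I$. The isomorphism class of the pair $(L_p, \calC_p)$ is locally constant in $p$, and hence constant on the connected space $X_I^\tau(\bbC)$. The pair does not change when $p$ is replaced by its image under one of the morphisms $X_{I'}^\tau \to X_I^\tau$. Since $C$ is connected, any two members of $\calI$ are joined by a sequence of inclusions and reverse inclusions. Therefore all the pairs $(L_p, \calC_p)$, for all $I$, are isomorphic to a single pair $(L', \calC)$.

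Let $\Lam$ be the automorphism group of $(L', \calC)$, that is, the stabilizer of $\calC$ in $\Gam(L',N)$, and set $V = (L')^{(2)}$. Since $m \ge 2$ and $C$ is connected, some $I \in \calI$ has two elements, so $\calC$ has more than one vertex. By Proposition~\ref{prop:CC}, $\Lam$ is a torsion-free, Zariski dense, convex cocompact subgroup of $\SU(V) \cong \SU(n,1)$. In a basis of $L'$, its matrices have entries in $\sig_2(\calO) = \bbZ[\zeta]$.

For $I \in \calI$, define
\[
f_I : Y_I^\tau(\bbC) \lra \Lam \bs V^-
\]
as follows. Given a nonzero $v \in \ell_p$, choose an isomorphism $g : (L_p, \calC_p) \to (L', \calC)$, and let $f_I(v)$ be the $\Lam$-orbit of $g(v)$. This vector lies in $V^-$ by Proposition~\ref{prop:Conjugate}. Two choices of $g$ differ by an element of $\Lam$, so $f_I$ is well defined. It is continuous because $g$ can be chosen locally constant in $p$. It maps each fiber of $Y_I^\tau$ homeomorphically onto a fiber of $\Lam \bs V^-$, and
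\begin{equation}\label{eq:Compatible}
f_{I'} = f_I \circ r_{II'}^\tau \qquad \text{for } I \subset I'.
\end{equation}

Now let $Q$ be a finite covering of $\Lam \bs V^-$. By Lemma~\ref{lem:Cone}, it suffices to show that $Q$ is fiberwise trivial. Set $Q_I = f_I^* Q$. By \eqref{eq:Compatible} there are isomorphisms $Q_{I'} \cong (r_{II'}^\tau)^* Q_I$, and they are transitive for $I \subset I' \subset I''$. Applying Lemma~\ref{lem:Riemann} for $\tau^{-1}$ gives finite coverings $P_I$ of $Y_I(\bbC)$ with transitive isomorphisms $P_{I'} \cong r_{II'}^* P_I$. Pulling back by \eqref{eq:Y}, we obtain finite coverings $\wt{P}_I$ of the cones $C_I$ with transitive isomorphisms
\[
\wt{P}_{I'} \cong \wt{P}_I|_{C_{I'}}.
\]

Use these isomorphisms to glue the $\wt{P}_I$ into a space $\wt{P}$ over $C$. We check that $\wt{P}$ is a covering. Given $v \in C$, let $I = \{j : v \in C_j\}$, and choose a convex open neighborhood $O$ of $v$ in $(L^{(1)})^-$ that misses $C_j$ for all $j \notin I$. For each nonempty $K \subset I$, the set $O \cap C_K$ is convex and contains $v$. Thus $\wt{P}_K$ is canonically trivialized over it by its fiber at $v$. These trivializations agree under the gluing maps, so they trivialize $\wt{P}$ over $O \cap C$.

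By Proposition~\ref{prop:Sphere}, the covering $\wt{P}$ is trivial over every punctured line in $C$. Hence each $P_I$ is fiberwise trivial. The fibers of $Y_I^\tau$ are the conjugates of the fibers of $Y_I$, so $Q_I$ is fiberwise trivial by Lemma~\ref{lem:Riemann}. Therefore $Q$ is trivial over one fiber of $\Lam \bs V^-$. Since the base is connected, $Q$ is trivial over every fiber. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Covers}]
Let $z$ generate the center of $G_\infty$. Then $\pi_1(\SU(n,1)) = \langle z^{n+1} \rangle$, and $G_d = G_\infty/\langle z^d \rangle$ for finite $d$. A finite index subgroup of $\Lam_d$ pulls back to a finite index subgroup of $\wt{\Lam}$, so by Theorem~\ref{thm:Main} it contains the image of $z^{n+1}$. This image is nontrivial unless $d$ divides $n+1$, and it has finite order when $d$ is finite. If $d$ divides $n+1$, then $\Lam_d$ is finitely generated and linear, hence residually finite.
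\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:RankOne}]
One direction is Malcev's theorem. For the other, suppose that $G$ is not linear. The simply connected groups of rank one that are not of type $\mathfrak{su}(n,1)$ are $\Spin(k,1)$ for $k \ge 3$, $\Sp(k,1)$ for $k \ge 2$, and $\mathrm{F}_4^{(-20)}$. They are linear, and so are their central quotients. Thus $G = G_d$ for some $n \ge 3$ and some $d$ not dividing $n+1$. Corollary~\ref{cor:Covers} now applies to the finitely generated discrete subgroup $\Lam_d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Hyperbolic}]
Take $n = 3$. Then $\Lam$ is hyperbolic and embeds in $\GL_4(\calO) < \GL_{16}(\bbZ)$. The required extension is the preimage of $\Lam$ in the $k$-fold cover of $\SU(3,1)$. It splits over no finite index subgroup, so its class in $H^2(\Lam, \bbZ/k)$ is nonzero on every finite index subgroup. A class of positive degree pulled back from the profinite completion vanishes on some finite index subgroup, so $\Lam$ is not good.
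\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Manifold}]
The complement of the zero section in $\calL$ is $\Lam \bs V^-$. Suppose that $c_1(\calL)$ becomes divisible by $k \ge 2$ on a finite cover $M'$ of $M$. Then the pullback of $\calL$ is the $k^{th}$ power of a topological line bundle $\calL'$ on $M'$. The $k^{th}$ power map makes the complement of the zero section in $\calL'$ a finite covering of $\Lam \bs V^-$ that is not fiberwise trivial. This contradicts Theorem~\ref{thm:Main} and Lemma~\ref{lem:Cone}.

The class $w_2(M')$ is the reduction modulo $2$ of the pullback of $(n+1)c_1(\calL)$. For even $n$ it is nonzero by the case $k = 2$, so $M'$ is not spin.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BakerCooper}
M.~Baker and D.~Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. \textbf{1} (2008).

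\bibitem{BirkenhakeLange}
C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem{BHC}
A.~Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. \textbf{75} (1962).

\bibitem{CDP}
M.~Coornaert, T.~Delzant, and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{CremaschiSouto}
T.~Cremaschi and J.~Souto, \emph{Discrete groups without finite quotients}, arXiv:1804.01047.

\bibitem{Deligne}
P.~Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris \textbf{287} (1978).

\bibitem{DoiNaganuma}
K.~Doi and H.~Naganuma, \emph{On the algebraic curves uniformized by arithmetical automorphic functions}, Ann. of Math. \textbf{86} (1967).

\bibitem{Gitik}
R.~Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra \textbf{217} (1999).

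\bibitem{SGA1}
A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Hill1}
R.~M.~Hill, \emph{Fractional weight multiplier systems on $\SU(d,1)$}, preprint, 2021.

\bibitem{Hill2}
R.~M.~Hill, \emph{Residual finiteness and cuspidal cohomology of Picard modular surfaces}, arXiv:2609.07639.

\bibitem{KapovichKollar}
M.~Kapovich and J.~Koll\'ar, \emph{Fundamental groups of links of isolated singularities}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem{KudlaRapoport}
S.~Kudla and M.~Rapoport, \emph{Special cycles on unitary Shimura varieties II: Global theory}, J. Reine Angew. Math. \textbf{697} (2014).

\bibitem{LeeMiasnikov}
W.~Lee and A.~Miasnikov, \emph{Exotic torsion-free hyperbolic groups from a new model of random groups I}, arXiv:2612.02155.

\bibitem{Millson}
J.~J.~Millson, \emph{Real vector bundles with discrete structure group}, Topology \textbf{18} (1979).

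\bibitem{MilneSuh}
J.~S.~Milne and J.~Suh, \emph{Nonhomeomorphic conjugates of connected Shimura varieties}, Amer. J. Math. \textbf{132} (2010).

\bibitem{OpenAI}
OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Raghunathan}
M.~S.~Raghunathan, \emph{Torsion in cocompact lattices in coverings of $\Spin(2,n)$}, Math. Ann. \textbf{266} (1984).

\bibitem{SandhuThom}
H.~Sandhu and A.~Thom, \emph{An example of a non-sofic hyperbolic group}, arXiv:2610.24836.

\bibitem{Serre}
J.-P.~Serre, \emph{Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes}, C. R. Acad. Sci. Paris \textbf{258} (1964).

\bibitem{Shimura}
G.~Shimura, \emph{On analytic families of polarized abelian varieties and automorphic functions}, Ann. of Math. \textbf{78} (1963).

\bibitem{Simpson}
C.~Simpson, \emph{Local systems on proper algebraic $V$-manifolds}, Pure Appl. Math. Q. \textbf{7} (2011).

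\bibitem{StoverSurvey}
M.~Stover, \emph{Residual finiteness and discrete subgroups of Lie groups}, arXiv:2407.07680.

\bibitem{ST1}
M.~Stover and D.~Toledo, \emph{Residually finite lattices in $\wt{\PU(2,1)}$ and fundamental groups of smooth projective surfaces}, arXiv:2105.12772.

\bibitem{ST2}
M.~Stover and D.~Toledo, \emph{Residual finiteness for central extensions of lattices in $\PU(n,1)$ and negatively curved projective varieties}, arXiv:2108.12404.

\end{thebibliography}

\end{document}
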